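# Optimal-rate universality for the largest eigenvalue of a sum of independent random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a sum of independent self-adjoint $d\times d$ random matrices whose centered summands have norm at most $R$. Let $G$ be the Gaussian matrix with the same mean and covariance. We prove that their largest eigenvalues agree to within $\sigma_*\sqrt{\log d}+R\log d$, up to a logarithmic factor, where $\sigma_*^2$ is the weak variance. No structure is assumed, and the bound is optimal up to that factor. The best previous errors scaled as $R^{1/3}$ (two-sided) and $R^{1/2}$ (one-sided). The proof uses anti-symmetric multipliers to place two models in one polynomial family, and then applies the maximum principle.

## 1. Introduction

Fix $d\ge2$ and any $L\ge 1+\log d$. Let
$$X=A+\sum_{i=1}^n Z_i,$$
where $A$ is a deterministic self-adjoint $d\times d$ matrix and the $Z_i$ are independent, centered and self-adjoint, with $\|Z_i\|\le R$. Let $G$ be the Gaussian matrix with the same mean and entrywise covariance as $X$. Put
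$$\sigma^2=\Big\|\sum_i\mathbb EZ_i^2\Big\|,\qquad \sigma_*^2=\sup_{|u|=1}\sum_i\mathbb E\langle u,Z_iu\rangle^2 .$$
Throughout, $C$ and $c$ denote positive absolute constants.

### Previous results

Sharp matrix concentration inequalities rest on comparing $X$ with $G$. Brailovskaya and van Handel [BH, Corollary 2.7] proved
$$|\mathbb E\lambda_{\max}(X)-\mathbb E\lambda_{\max}(G)|\le C\big(\sigma_*\sqrt L+R^{1/3}\sigma^{2/3}L^{2/3}+RL\big).\tag{1}$$
Their $\sigma_*$ is within a factor 2 of ours, by polarization. In 2026, Tropp [T26, Theorem 1.1] improved one direction:
$$\mathbb E\lambda_{\max}(X)-\mathbb E\lambda_{\max}(G)\le C\big(\sigma_*\sqrt L+\sqrt{R\phi L}+RL\big),\qquad \phi=\mathbb E\lambda_{\max}(G-A).\tag{2}$$
To my knowledge, these are the best general bounds.

In typical applications $\sigma_*,R\ll\sigma\lesssim\phi$, so the middle terms dominate. For $n$ summands of norm $n^{-1/2}$, they give the rates $n^{-1/6}$ and $n^{-1/4}$. This left open whether the Berry–Esseen rate $n^{-1/2}$ holds.

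For maxima of finitely many coordinates, near-$n^{-1/2}$ rates were recently obtained in [LM, CCKK]. Applying those results to $\lambda_{\max}$ through a net costs a power of $d$.

### New results

The middle terms in (1) and (2) can be removed.

**Theorem 1.** Let $\varepsilon=\sigma_*\sqrt L+RL$ and $\ell=\log(e+\sigma\sqrt L/\varepsilon)$. Then
$$|\mathbb E\lambda_{\max}(X)-\mathbb E\lambda_{\max}(G)|\le C\varepsilon\ell^7,$$
$$\mathbb P\big(|\lambda_{\max}(X)-\mathbb E\lambda_{\max}(G)|>C\varepsilon\ell^7\big)\le e^{-L}.$$
The same bounds hold for $\lambda_{\min}$ and for the operator norm.

Thus $\sigma$ enters only through a logarithm. The factor $\ell$ depends only on the ratio of the spectral width $\sigma\sqrt L$ to the error $\varepsilon$.

**Example.** Let $X$ be $n^{-1/2}$ times a sum of $n\le2^q$ independent uniformly random signed Pauli strings on $q$ qubits. Then $G$ is a normalized GUE matrix, $\sigma=1$, $\sigma_*=2^{-q/2}$ and $R=n^{-1/2}$. The following numbers of terms suffice for accuracy $\delta\le1/2$ at the edge.

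| Bound | Sufficient order of $n$ | Direction |
|---|---|---|
| (1) | $q^4\delta^{-6}$ | both |
| (2) | $q^2\delta^{-4}$ | upper |
| Theorem 1 | $q^2\delta^{-2}\log^{14}(1/\delta)$ | both |

Section 6 derives a sharper matrix Bernstein inequality and a bootstrap for the operator norm.

### Sharpness

- *The order $\varepsilon$ is attained.* Let $X$ be diagonal with $d=2^m$ independent entries, each a sum of $m$ random signs. Then $R=1$ and $\varepsilon\asymp RL\asymp m$. Here $\lambda_{\max}(X)\le m$, while $\mathbb E\lambda_{\max}(G)\sim m\sqrt{2\log2}$.
- *The gap need not shrink as $\sigma/R$ grows.* Let $Z_i=u_iu_i^*-I/d$, with $u_i$ uniform on the complex unit sphere, and let $n/d\to\kappa\ge1$. Then $R\le1$, $\sigma\to\sqrt\kappa$ and $\sigma_*\sqrt{\log d}\to0$. The Marchenko–Pastur and semicircle edges give $\lambda_{\max}(X)\to2\sqrt\kappa+1$ and $\lambda_{\max}(G)\to2\sqrt\kappa$.
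- *The term $\sigma_*\sqrt L$ is needed in the tail bound*, already for scalar sums.

I do not know whether any power of $\ell$ is necessary. Because of this factor, (1) or (2) can be smaller when their middle term is already close to $\varepsilon$. The theorem does not address interior gaps of the spectrum or Tracy–Widom fluctuations.

### Method and credit

The multipliers of Section 3 echo the anti-symmetric multiplier bootstrap of Lob, Singh and Vijaykumar [LSV], which builds on [SV]. They give two summands weights of opposite sign, so that a shared bias cancels without being estimated.

We use a similar cancellation one moment higher. We tilt the multipliers of two summands with equal covariance in opposite directions. The tilt produces a pole in the multiplier size $s$, and the shared covariance cancels it. Both models then lie in one family whose moments are polynomials in $s$.

Exploiting polynomial dependence on a parameter follows Chen, Garza-Vargas, Tropp and van Handel [CGTH], whose parameter is the inverse dimension. Thinning and rescaling of summands appears in a different way in [AL]. Step 1 of Section 4 is inspired by Gårding's convexity theorem and the Phragmén–Lindelöf principle. Lemma 2 is a restricted isometry estimate of the type proved by Liu [Liu]. Its proof uses the repeated-measurement device of quantum learning theory.

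## 2. Concentration

For $\rho>0$ and $\ell\ge1$, call a finite family of independent centered self-adjoint matrices **$(\rho,\ell)$-admissible** if
$$\|Z_i\|\le\rho,\qquad \sigma_*\le\rho\sqrt L,\qquad \sigma\le e^\ell\rho\sqrt L .$$
Admissibility persists when $\rho$ is increased. The family in Theorem 1 is admissible with $\rho=\varepsilon/L$.

We use two standard facts from [T12]. The matrix Bernstein inequality gives
$$\Big(\mathbb E\Big\|\sum_iZ_i\Big\|^2\Big)^{1/2}\le C_B(\sigma\sqrt L+RL).\tag{3}$$
For independent matrices $0\preceq P_i\preceq I$ of dimension $d'$, Lieb's theorem and $\log\mathbb Ee^{P_i}\preceq2\mathbb EP_i$ give
$$\mathbb E\exp\lambda_{\max}\Big(\sum_i(P_i-2\mathbb EP_i)\Big)\le d'.\tag{4}$$

**Lemma 2.** For a $(\rho,\ell)$-admissible family, $V=\sup_{|u|=1}\sum_i\langle u,Z_iu\rangle^2$ satisfies $\mathbb EV\le C\rho^2L\ell^2$.

*Proof.* Take $\rho=1$ and write $f_i(u)=\langle u,Z_iu\rangle$. Let $J=\lceil2\ell\rceil$, $t_0=2^{-J}\le e^{-\ell}$ and $\varphi(x)=\min(x^2,t_0^2)$. For $|x|\le1$,
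$$x^2\le\varphi(x)+4\sum_{t\in\{2^{-1},\dots,2^{-J}\}}t^2\mathbf 1\{|x|\ge t\}.\tag{5}$$
The function $\varphi$ is $2t_0$-Lipschitz. With independent signs $\epsilon_i$, symmetrization, contraction and (3) give
$$\mathbb E\sup_u\sum_i\varphi(f_i(u))\le\sigma_*^2+4t_0\,\mathbb E\Big\|\sum_i\epsilon_iZ_i\Big\|\le CL .$$

Fix a level $t$ and put $m=\lceil400\ell/t^2\rceil$. On $(\mathbb C^d)^{\otimes m}$, let $\bar Z_i$ be the average of the $m$ operators that apply $Z_i$ to one tensor factor. Let $P_i$ be its spectral projection onto $\{|x|\ge t/2\}$.

Given $Z_i$, let $\zeta_1,\dots,\zeta_m$ be independent samples from the spectral measure of $Z_i$ at $u$, with average $\bar\zeta$. Then
$$\pi_i(u):=\langle u^{\otimes m},P_iu^{\otimes m}\rangle=\mathbb P_\zeta(|\bar\zeta|\ge t/2).$$
Each $\zeta_j$ lies in $[-1,1]$, has mean $f_i(u)$, and has variance at most $w_i=\langle u,Z_i^2u\rangle\le1$. For $\theta=t/8$, the bound $e^x\le1+x+x^2$ on $[-1,1]$ yields
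$$\mathbb E_\zeta\cosh\big(\theta m(\bar\zeta-f_i)\big)-1\le e^{m\theta^2w_i}-1\le w_ie^{m\theta^2}.$$
By Markov's inequality,
$$\mathbb P_\zeta(|\bar\zeta-f_i|\ge t/4)\le\frac{w_ie^{mt^2/64}}{\cosh(mt^2/32)-1}\le e^{-2\ell}w_i\le\frac12 .$$
Therefore
$$\tfrac12\mathbf 1\{|f_i|\ge t\}\le\pi_i\le\mathbf 1\{|f_i|\ge t/4\}+e^{-2\ell}w_i .$$

Let $\Lambda_t=\lambda_{\max}(\sum_i(P_i-2\mathbb EP_i))$. Since $\sum_i\mathbb Ew_i\le e^{2\ell}L$, for every unit vector $u$ we have
$$\tfrac12\sum_i\mathbf 1\{|f_i(u)|\ge t\}\le\Lambda_t+2\sum_i\mathbb P(|f_i(u)|\ge t/4)+2L .$$
Multiply by $t^2$ and sum over the levels. The last two terms contribute at most $C(\sigma_*^2+L)$, uniformly in $u$. By (4), $t^2\mathbb E\Lambda_t\le t^2m\log d\le C\ell L$ at each of the $J$ levels. Now apply (5). ∎

**Lemma 3.** There is an absolute constant $C_0\ge C_B$ with the following property. For every $(\rho,\ell)$-admissible family and every $A$, the variable $F=\lambda_{\max}(A+\sum_iZ_i)$ satisfies
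$$\mathbb E\exp\Big(\pm\frac{F-\mathbb EF}{C_0\rho\ell}\Big)\le e^L .$$

*Proof.* We use the entropy method [BLM, Chapter 6]. Take $\rho=1$, and let $F_i$ be $F$ with $Z_i$ resampled. Testing on a top eigenvector gives
$$V_+:=\sum_i\mathbb E[(F-F_i)_+^2\mid Z]\le V+\sigma_*^2 .$$
As a supremum of sums of independent $[0,1]$-valued terms, $V$ is self-bounding. Hence $\log\mathbb Ee^V\le(e-1)\mathbb EV$ [BLM, Theorem 6.12]. Lemma 2 gives $\nu:=\log\mathbb Ee^{V_+}\le CL\ell^2$.

Let $|\theta|\le1/4$. Tensorization of entropy, the bound $\operatorname{Ent}(e^f)\le\operatorname{Cov}(f,e^f)$ and $|F-F_i|\le2$ give
$$\operatorname{Ent}(e^{\theta F})\le2\theta^2\,\mathbb E[e^{\theta F}V_+]\le2\theta^2\big(\operatorname{Ent}(e^{\theta F})+\nu\,\mathbb Ee^{\theta F}\big).$$
The second inequality is entropy duality. Thus $\operatorname{Ent}(e^{\theta F})\le4\nu\theta^2\mathbb Ee^{\theta F}$, and Herbst's argument gives $\log\mathbb Ee^{\theta(F-\mathbb EF)}\le4\nu\theta^2$. Take $\theta=\pm1/(C_0\ell)$. ∎

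## 3. Anti-symmetric multipliers

Let $(Z_i)$ and $(Z_i')$ be independent families of bounded independent centered matrices. Assume that $Z_i$ and $Z_i'$ have the same covariance for each $i$. Let
$$\mathbb S=\{s\in\mathbb R:|s|\ge1\}.$$
For $s\in\mathbb S$, draw pairs of multipliers, independent of each other and of the matrices:
$$(\xi_i,\xi_i')=\begin{cases}(s,0)&\text{with probability }(1+1/s)/(2s^2),\\ (0,s)&\text{with probability }(1-1/s)/(2s^2),\\ (0,0)&\text{otherwise.}\end{cases}$$
Define
$$Y_i(s)=\xi_iZ_i-\xi_i'Z_i',\qquad X_s=A+\sum_iY_i(s).\tag{6}$$
Then $X_1=A+\sum_iZ_i$, $X_{-1}=A+\sum_iZ_i'$, and $\|Y_i(s)\|\le|s|\max(\|Z_i\|,\|Z_i'\|)$.

**Lemma 4.** The matrix $Y_i(s)$ is centered and has the covariance of $Z_i$. For every $j$, the function $s\mapsto\mathbb E\operatorname{tr}X_s^j$ agrees on all of $\mathbb S$ with one real polynomial of degree at most $j$.

*Proof.* Write $\mu_r=\mathbb EZ_i^{\otimes r}$ and $\mu_r'=\mathbb E(Z_i')^{\otimes r}$. For $r\ge1$,
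$$\mathbb EY_i(s)^{\otimes r}=\frac{s^{r-2}}2\big(\mu_r+(-1)^r\mu_r'\big)+\frac{s^{r-3}}2\big(\mu_r-(-1)^r\mu_r'\big).$$
For $r=1$ this vanishes. For $r=2$ the anti-symmetric term $(\mu_2-\mu_2')/(2s)$ vanishes, leaving $\mu_2$. For $r\ge3$ it is a polynomial of degree at most $r-2$. Expand $\operatorname{tr}X_s^j$ in matrix entries and use independence. ∎

## 4. The edge of a polynomial family moves slowly

**Proposition 5.** Let $K\ge100$. Let $(X_s)_{s\in\mathbb S}$ be random self-adjoint $d\times d$ matrices, and let $g:\mathbb S\to\mathbb R$ be continuous. Put
$$U_s=\frac L{|s|}\max\big\{|\lambda_{\max}(X_s)-g(s)|,\ -K-\lambda_{\min}(X_s)\big\}.$$
Assume:

- **(a)** for each $j$, $\mathbb E\operatorname{tr}X_s^j$ is a polynomial in $s$ of degree at most $j$;
- **(b)** $\mathbb Ee^{U_s}\le e^{4L}$ and $g(s)\le K$ for all $s\in\mathbb S$;
- **(c)** $g(1)\ge-K$, and $g(s)\le g(1)+4$ for $s\in I:=[1,1+K^{-2}]$.

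Then $g(-1)\le g(1)+C\log^5K$.

Throughout this section,
$$D=K^{10},\qquad\gamma=1/\log D\le1/40,\qquad\Omega=\mathbb C\setminus\mathbb S .$$

Let $T_k$ be the Chebyshev polynomial. A real polynomial of degree at most $k$ that is bounded by 1 on $[-1,1]$ is bounded by $|T_k(y)|\le(2|y|)^k$ at real $y$ with $|y|\ge1$. Also,
$$T_k(1+2y)=\cosh(2k\operatorname{arsinh}\sqrt y)\qquad(y\ge0).\tag{7}$$
So a polynomial grows like $e^{a\sqrt x}$ at distance $x$ beyond an interval on which it is bounded. Against the tails in (b), this costs a factor $e^{Ca^2|s|/L}$. The exponent is only linear in $|s|$, so the maximum principle loses just a logarithm.

**Lemma 6.** Assume (a) and (b). Let $H$ be a real polynomial of degree at most $k$ with $|H|\le1$ on $[-D,0]$, and suppose $a:=2k/\sqrt D\ge LK^{-2}$. Let $m$ be a real affine function with $|m(s)|\le5K|s|$ on $\mathbb S$. Let $\psi$ be the polynomial given on $\mathbb S$ by
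$$\psi(s)=\mathbb E\operatorname{tr}H(X_s-m(s)).$$
Let $\Phi$ be continuous and bounded below on $\mathbb C$, superharmonic on $\Omega$, and at least $\sqrt{(g-m)_+}$ on $\mathbb S$. Then for all $z\in\mathbb C$,
$$\log|\psi(z)|\le a\Phi(z)+5L+\frac{Ca^2}{\gamma L}(1+|z|).$$

*Proof.* By (7), $|H(x)|\le\exp\big(a\sqrt{\operatorname{dist}(x,[-D,0])}\big)$ for real $x$.

Put $S=K^8$, and first let $1\le|s|\le S$. Then $m(s)-D\le-K$. So every eigenvalue of $X_s-m(s)$ is within $(g(s)-m(s))_++|s|U_s/L$ of $[-D,0]$. Since $a\sqrt{|s|U_s/L}\le U_s+a^2|s|/(4L)$, assumption (b) gives
$$\log|\psi(s)|\le a\sqrt{(g(s)-m(s))_+}+5L+\frac{a^2|s|}{4L}.$$

On $[1,S]$ we have $(g-m)_+\le D$. Also $2k=a\sqrt D\le a^2S/L$. Hence $\log|\psi|\le5L+2a^2S/L$ on $[1,S]$. By (a), $\deg\psi\le k$. The Chebyshev bound therefore gives, for $|s|\ge S$,
$$\log|\psi(s)|\le5L+\frac{a^2S}L\Big(2+\log\frac{8|s|}S\Big).$$
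As $S^\gamma\le e$, the two ranges combine to
$$\log|\psi(s)|\le a\Phi(s)+5L+\frac{Ca^2}L|s|^{1-\gamma}\qquad(s\in\mathbb S).\tag{8}$$

Using the principal branch, define
$$b(z)=1+\gamma^{-1}\operatorname{Re}\,(1-z^2)^{(1-\gamma)/2}.$$
This function is harmonic on $\Omega$ and extends continuously to $\mathbb C$. Since $\cos(\pi(1-\gamma)/2)\ge\gamma$,
$$|z|^{1-\gamma}\le b(z)\le2\gamma^{-1}(1+|z|).$$
The function $\log|\psi|-a\Phi-5L-Ca^2b/L$ is upper semicontinuous on $\mathbb C$ and subharmonic on $\Omega$. It is nonpositive on $\mathbb S$ by (8), and it tends to $-\infty$ at infinity. By the maximum principle it is nonpositive everywhere. ∎

We now prove Proposition 5 in two steps.

### Step 1: the edge grows at most linearly

**Claim.** There is an absolute constant $c_2\in(0,1]$ such that, with $s_0=1/(c_2\gamma)$ and $\bar g=\max_{1\le|s|\le s_0}g(s)$,
$$g(s)\le\bar g+M_0|s|\quad\text{on }\mathbb S,\qquad M_0=C\gamma^{-3}.\tag{9}$$

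Note that $|\bar g|\le K$. Let
$$M=\sup_{s\in\mathbb S}\frac{g(s)-\bar g}{|s|^{1-\gamma}}.$$
It suffices to show $M\le C\gamma^{-3}$, so assume $M\ge1$. Since $g-\bar g\le2K$, the supremum is attained at some $s_1$ with $s_0<|s_1|\le K^2$. The rest of this step does not use (c), so by reflection we may assume $s_1>0$.

*An affine shift.* Write $h=g(s_1)-\bar g\le2K$ and $t=s/s_1$. Then $g(s)\le\bar g+h|t|^{1-\gamma}$. Let $m$ be the tangent to this majorant at $t=-1$:
$$m(s)=\bar g+h\big(\gamma-(1-\gamma)t\big).$$
It satisfies $|m(s)|\le5K|s|$. Put $x_1=g(s_1)-m(s_1)=2(1-\gamma)h$, so that $h\le x_1\le2h$.

The function $q(t)=\gamma+(1-\gamma)t-t^{1-\gamma}$ satisfies $q(1)=q'(1)=0$ and $q''(t)=\gamma(1-\gamma)t^{-1-\gamma}$. Thus $q\ge0$ on $[0,\infty)$ and $q\ge c\gamma$ on $[2,4]$. We have $g-m\le-hq(|t|)$ for $s<0$, and $g-m\le x_1t-hq(t)$ for $s>0$. Hence, for an absolute constant $c_1\in(0,1]$,
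$$\sqrt{(g-m)_+}\le\sqrt{x_1}\,\big(\sqrt{t_+}-c_1\gamma\mathbf 1_{[2,4]}(t)\big).\tag{10}$$

*A majorant.* Let $\chi$ be the Poisson extension of $(1-|t-3|)_+$ to both half-planes. It is continuous and takes values in $[0,1]$. It is harmonic off $\mathbb R$ and vanishes on $\mathbb R\setminus[2,4]$, so it is subharmonic off $[2,4]$. Define
$$\Phi(z)=\sqrt{x_1}\,\Big(\operatorname{Re}\sqrt{(z+1)/s_1}-c_1\gamma\,\chi(z/s_1)\Big).$$
Both $(-\infty,-1]$ and $[2s_1,4s_1]$ lie in $\mathbb S$, so $\Phi$ is superharmonic on $\Omega$. By (10), it satisfies the hypotheses of Lemma 6.

Let $\bar\chi>0$ be the mean of $\chi$ over the circle $|z-1|=1/2$, and set $c_2=c_1\bar\chi/2$. Since $s_1>1/(c_2\gamma)$, the mean of $\Phi$ over $|z-s_1|=s_1/2$ is
$$\sqrt{x_1}\,\big(\sqrt{1+1/s_1}-2c_2\gamma\big)\le\sqrt{x_1}\,(1-c_2\gamma).$$

*A test polynomial.* Take $H(x)=T_j(1+2x/D)^2$ with $j=\lceil L\sqrt{\gamma D/s_1}\rceil$. Then $a=4j/\sqrt D\asymp L\sqrt{\gamma/s_1}$, and $a\ge LK^{-2}$. The function $\log|\psi|$ is subharmonic on all of $\mathbb C$. Averaging Lemma 6 over the circle therefore gives
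$$\log\psi(s_1)\le a\sqrt{x_1}\,(1-c_2\gamma)+CL.\tag{11}$$

Suppose $x_1\ge5s_1$. By (b), with probability at least $1/2$ we have $\lambda_{\max}(X_{s_1})-m(s_1)\ge x_1-5s_1$. The polynomial $H$ is nonnegative on $\mathbb R$ and increasing on $[0,\infty)$. By (7), $H(x)\ge\frac14\exp\big(a\sqrt x\,(1-x/D)\big)$ for $x\ge0$. Thus
$$\log\psi(s_1)\ge a\sqrt{x_1}\,\Big(1-\frac{5s_1}{x_1}-\frac{x_1}D\Big)-\log8.\tag{12}$$
Since $x_1\le4K$, we have $x_1/D\le x_1^{-1/2}$. Comparing (11) and (12) gives
$$c_2\gamma\le\frac{5s_1}{x_1}+\frac{x_1}D+\frac{CL}{a\sqrt{x_1}}\le C\sqrt{\frac{s_1}{\gamma x_1}} .$$
So $x_1\le C\gamma^{-3}s_1$. This also holds if $x_1<5s_1$. Finally, $s_1^\gamma\le e$, so $M=hs_1^{\gamma-1}\le ex_1/s_1\le C\gamma^{-3}$. This proves (9).

### Step 2: comparison with $s=1$

Let $\Delta=\bar g-g(1)\in[0,2K]$. Since $g(-1)\le\bar g$, it suffices to show $\Delta\le C_3\gamma^{-5}$. Suppose instead that $\Delta>C_3\gamma^{-5}$.

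Put $N=\lceil C_2L/\gamma\rceil\ge40L$. We choose the absolute constant $C_2\ge1$ large, and then $C_3$ large in terms of $C_2$. The constants $C,c$ below depend on neither. Pick $s_2$ with $1\le|s_2|\le s_0$ and $g(s_2)=\bar g$.

*A test polynomial.* Let $j=\lceil\sqrt{8D/\Delta}\rceil$, so that $8D/\Delta\le j^2\le9D/\Delta$. Define the polynomial
$$f(x)=\frac{1-T_j(1+2x/D)}{-2j^2x/D}.$$
At $x=-D\sin^2\vartheta$ it is the Fejér kernel:
$$f(x)=\frac{\sin^2j\vartheta}{j^2\sin^2\vartheta}=\frac1{j^2}\sum_{p,p'=1}^j\cos\big(2(p-p')\vartheta\big).$$
Hence, on $[-D,0]$,
$$0\le f\le1,\qquad 1-\frac{18|x|}\Delta\le f(x)\le\frac\Delta{8|x|}.$$
Let $H=\sum_{i\ge N/2}\binom Nif^i(1-f)^{N-i}$. Then $0\le H\le1$ on $[-D,0]$. By Hoeffding's inequality,
$$H\ge\tfrac12\ \text{ on }[-\Delta/100,0],\qquad H\le e^{-N/8}\ \text{ on }[-D,-\Delta/2].\tag{13}$$
Take $k=Nj$, so that $a\asymp N/\sqrt\Delta$ and $a\ge LK^{-2}$. Take the constant function $m=\bar g+\Delta/200$, and let $\psi$ be as in Lemma 6.

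*Values on the real axis.* For $1\le|s|\le s_0$, let $B_s=\{U_s>\tau\}$, where $\tau=L\Delta/(200s_0)$. For large $C_3$ we have $\tau\ge4N$ and $a^2s_0/L\le L$. Since $g(s)\le m$,
$$|\operatorname{tr}H(X_s-m)|\le d\exp\big(a\sqrt{s_0U_s/L}\big)\le d\exp(U_s/2+L).$$
By (b), $\mathbb P(B_s)\le1/2$ and
$$\mathbb E\big[|\operatorname{tr}H(X_s-m)|\,\mathbf 1_{B_s}\big]\le e^{6L-\tau/2}\le e^{-N}.$$

Off $B_s$, the spectrum of $X_s-m$ lies in $[-D,0]$. For $s=s_2$, its top eigenvalue then lies in $[-\Delta/100,0]$. For $s\in I$, assumption (c) places its top eigenvalue below $4-\Delta\le-\Delta/2$. So (13) gives
$$\psi(s_2)\ge\tfrac14-e^{-N}\ge\tfrac18,\qquad\max_I|\psi|\le de^{-N/8}+e^{-N}\le e^{-N/10}.\tag{14}$$

*Values in the plane.* By (9), $(g(s)-m)_+\le M_0(|s|-r)_+$, where $r=\Delta/(200M_0)\ge2$. With $\zeta=\sqrt{1-z^2}$, define
$$\Phi(z)=C\sqrt{M_0}\,\big(\operatorname{Re}\sqrt{r+\zeta}-\sqrt r\big).$$
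As $\operatorname{Re}\zeta>0$ on $\Omega$, this function is nonnegative and harmonic there. It extends continuously to $\mathbb C$, because the two boundary values of $\zeta$ on $\mathbb S$ are conjugate.

For real $|s|\ge r$ we have $\zeta=\pm iy$ with $y\ge|s|/2\ge r/2$. By homogeneity, $\operatorname{Re}\sqrt{r+iy}-\sqrt r\ge c\sqrt y$ in this range. Thus $\Phi\ge\sqrt{(g-m)_+}$ on $\mathbb S$. Moreover, $|\sqrt{r+\zeta}-\sqrt r|\le|\zeta|/\sqrt r$, so $\Phi(z)\le CM_0(1+|z|)/\sqrt\Delta$.

For $|z|\le10s_0$, Lemma 6 now gives
$$\log|\psi(z)|\le5L+\frac C\gamma\Big(\frac{NM_0}\Delta+\frac{N^2}{\gamma L\Delta}\Big)\le5L+\frac{CC_2^2L}{\gamma^5\Delta}\le6L.\tag{15}$$

*The contradiction.* Put $\eta=K^{-2}$ and $z(w)=1+\eta/2+\eta(w+w^{-1})/4$. This map sends the unit circle onto $I$. We have $s_2=z(w_2)$ for some $w_2$ with $1\le|w_2|\le\varrho:=10s_0/\eta$. The circle $|w|=e\varrho$ is mapped into $\{|z|\le10s_0\}$, and $\log(e\varrho)\le C/\gamma$.

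Apply Hadamard's three-circles theorem to $\psi(z(w))$ on $1\le|w|\le e\varrho$. By (14) and (15),
$$\log|\psi(s_2)|\le6L-\frac N{10\log(e\varrho)}\le(6-cC_2)L .$$
For large $C_2$ this contradicts $\psi(s_2)\ge1/8$. Proposition 5 is proved. ∎

## 5. Proof of Theorem 1

We first compare two bounded models.

**Proposition 7.** Let $(Z_i)$ and $(Z_i')$ be $(\rho,\ell)$-admissible, with $Z_i$ and $Z_i'$ of equal covariance for each $i$. For every $A$,
$$\Big|\mathbb E\lambda_{\max}\Big(A+\sum_iZ_i\Big)-\mathbb E\lambda_{\max}\Big(A+\sum_iZ_i'\Big)\Big|\le C\rho L\ell^6 .$$

*Proof.* Take the two families independent. Rescale so that $C_0\rho\ell L=1$, and shift so that $\lambda_{\max}(A)=0$. By Lemma 4, the family $(Y_i(s))$ of (6) is $(|s|\rho,\ell)$-admissible. By (3),
$$\Big(\mathbb E\Big\|\sum_iY_i(s)\Big\|^2\Big)^{1/2}\le e^\ell+|s|.\tag{16}$$

*Truncating $A$.* Let $T=e^{2\ell}$, and define $\tilde A=\max(A,-T)$ by functional calculus. We claim that for every self-adjoint $W$,
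$$0\le\lambda_{\max}(\tilde A+W)-\lambda_{\max}(A+W)\le6\|W\|^2/T.\tag{17}$$
The lower bound holds since $\tilde A\succeq A$. Both eigenvalues lie in $[-\|W\|,\|W\|]$, so we may assume $\|W\|\le T/3$.

Let $u$ be a top unit eigenvector of $\tilde A+W$, with eigenvalue $\lambda$. Let $Q$ be the spectral projection of $A$ onto $(-\infty,-T)$. Then $(\lambda+T)Qu=QWu$, so $|Qu|\le3\|W\|/(2T)\le1/2$. For $u'=u-Qu$,
$$\langle u',(A+W)u'\rangle=\lambda|u'|^2-\langle u',WQu\rangle .$$
Dividing by $|u'|^2$ proves (17).

By (16) and (17), replacing $A$ by $\tilde A$ changes each of the two expectations by at most 24. So assume $-T\preceq A\preceq0$.

*Applying Proposition 5.* Take $X_s$ from (6), $K=100e^{2\ell}$, and $g(s)=\mathbb E\lambda_{\max}(X_s)-|s|$. This function is continuous, and (a) is Lemma 4.

For (b), inequality (16) gives $g\le K$ and $\mathbb E\lambda_{\max}(-X_s)\le K+|s|$. Lemma 3, applied to $X_s$ and to $-X_s$, then gives $\mathbb Ee^{U_s}\le4e^{2L}\le e^{4L}$.

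For (c), Jensen's inequality gives $g(1)\ge-1$. For $s\in I$, the summands of
$$X_s-X_1=\sum_i\big((\xi_i-1)Z_i-\xi_i'Z_i'\big)$$
are independent and centered, with norm at most $3\rho$. Their second moments are $(2-2\mathbb E\xi_i)\,\mathbb EZ_i^2$, and
$$2-2\mathbb E\xi_i=\frac{(2s+1)(s-1)}{s^2}\le3K^{-2}.$$
By (3), $\mathbb E\|X_s-X_1\|\le\sqrt3\,e^\ell/K+3\le4$. This proves (c).

Proposition 5 yields $\mathbb E\lambda_{\max}(X_{-1})-\mathbb E\lambda_{\max}(X_1)\le C\ell^5$. Exchange the two families and undo the scaling. ∎

**Proof of Theorem 1.** We prove the bounds for any $(\rho,\ell)$-admissible family, with $\varepsilon=\rho L$. Let $Z_{i1},Z_{i2},\dots$ be independent copies of $Z_i$, and put
$$X^{(k)}=A+2^{-k/2}\sum_i\sum_{p\le2^k}Z_{ip}.$$
The summands $2^{-k/2}Z_{ip}$ and $2^{-(k+1)/2}(Z_{i,2p-1}+Z_{i,2p})$ have equal covariance. Both families are $(2\rho,\ell)$-admissible. By Proposition 7,
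$$|\mathbb E\lambda_{\max}(X^{(k)})-\mathbb E\lambda_{\max}(X^{(k+1)})|\le C\varepsilon\ell^6 .$$

Every $X^{(k)}$ has Gaussian model $G$. For $k=\lceil6\ell\rceil$, the middle term of (1) for $X^{(k)}$ is at most
$$(2^{-k/2}\rho)^{1/3}(e^\ell\rho\sqrt L)^{2/3}L^{2/3}=2^{-k/6}e^{2\ell/3}\varepsilon\le\varepsilon .$$
So $|\mathbb E\lambda_{\max}(X^{(k)})-\mathbb E\lambda_{\max}(G)|\le C\varepsilon$. Summing the $k$ steps proves the expectation bound.

By Lemma 3, $|\lambda_{\max}(X)-\mathbb E\lambda_{\max}(X)|\le3C_0\varepsilon\ell$ except with probability $2e^{-2L}\le e^{-L}$. This gives the tail bound.

For $\lambda_{\min}$, apply the result to $-X$. For the norm, apply it to $X\oplus(-X)$ with $2L$ in place of $L$. That matrix has the same $R$, $\sigma$ and $\sigma_*$. ∎

## 6. Two consequences

### A sharper matrix Bernstein inequality

Let $A=0$, and let $v^2$ be the norm of the covariance matrix of the entries of $X$. Let $X_{\rm free}$ be the semicircular model of [BBH], for which $\|X_{\rm free}\|\le2\sigma$.

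**Corollary 8.**
$$\mathbb E\|X\|\le\|X_{\rm free}\|+C\sqrt{v\sigma}\,L^{3/4}+CRL\log^7\Big(e+\frac\sigma{R\sqrt L}\Big).$$

*Proof.* By [BBH, Corollary 2.2], $\mathbb E\|G\|\le\|X_{\rm free}\|+C\sqrt{v\sigma}L^{3/4}$. Apply Theorem 1. Since $\sigma_*\le\min(v,\sigma)$, its weak-variance term is at most
$$C\sigma_*\sqrt L\,\log^7(e+\sigma/\sigma_*)\le C\sqrt{\sigma_*\sigma L}\le C\sqrt{v\sigma}\,L^{3/4}.\qquad∎$$

Up to a constant, this is never worse than the bound obtained from (1), whose last terms are $R^{1/3}\sigma^{2/3}L^{2/3}+RL$.

### The anti-symmetric bootstrap in operator norm

Let $W_1,\dots,W_n$ be independent self-adjoint matrices with a common unknown mean $\Theta$ and sample mean $\bar W$. Define $\varepsilon$ and $\ell$ from $Z_i=(W_i-\Theta)/\sqrt n$. With independent standard Gaussians $h_{ij}$, the bootstrap of [LSV] is
$$\mathfrak B=\frac1n\sum_{i,j}h_{ij}\frac{W_i-W_j}{\sqrt2}.$$

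**Corollary 9.** With probability at least $1-Ce^{-L}$,
$$\Big|\,\|\mathfrak B\|-\sqrt n\,\|\bar W-\Theta\|\,\Big|\le C\varepsilon\ell^8 .$$

*Proof.* Put $\rho=\varepsilon/L$. Given the data, $\mathfrak B$ has the law of $\sum_ig_iZ_i-\bar g\sum_iZ_i$, where the $g_i$ are standard Gaussians with average $\bar g$. Each estimate below fails with probability at most $Ce^{-L}$.

We have $|\bar g|\le2\sqrt{L/n}$. The matrix Hoeffding inequality [T12] gives $\|\sum_iZ_i\|\le CR\sqrt{nL}$. So the second term has norm at most $CRL$.

Let $\epsilon_i$ be independent signs. The sums $\sum_iZ_i$ and $\sum_i\epsilon_iZ_i$ have the same Gaussian model. By Theorem 1, their norms differ by at most $C\varepsilon\ell^7$.

The proof of Lemma 3 gives $V\le C\rho^2L\ell^2$, and (4) gives $\|\sum_iZ_i^2\|\le2\sigma^2+2\rho^2L$. Conditionally on such data, $(\epsilon_iZ_i)$ is $(C\rho\ell,\ell)$-admissible, with Gaussian model $\sum_ig_iZ_i$. The norm of this model is $\sqrt V$-Lipschitz in $(g_i)$. By the admissible form of Theorem 1 and Gaussian concentration, $\|\sum_i\epsilon_iZ_i\|$ and $\|\sum_ig_iZ_i\|$ differ by at most $C\varepsilon\ell^8$. ∎
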